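\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\nn}{\mathbf{n}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}

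\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Special Lagrangian thimbles and Bridgeland stability on mirrors of toric Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove both directions of the correspondence between Bridgeland stable objects and special Lagrangians for the Landau--Ginzburg mirror of every toric Fano manifold, when the coefficients of the superpotential are large and generic and the K\"ahler form has a fixed explicit shape at infinity. Each stable object has a smooth embedded special Lagrangian representative, and these account for all special Lagrangians of finite mass, singular ones included. We also prove that connected special Lagrangians of finite mass are stable for Fan's non-geometric stability conditions on the mirror of $(\bP^1)^n$, answering his question.
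\end{abstract}

\tableofcontents

\section{Introduction.}

Thomas and Yau \cite{Tho,TY} predicted that a stability condition decides which Lagrangians of a Calabi--Yau manifold can be made special. In Joyce's formulation \cite{Joy}, the periods of the holomorphic volume form are the central charge of a Bridgeland stability condition \cite{Bri} on the Fukaya category, whose semistable objects are those with special Lagrangian representatives. See \cite{Li} for an account of this program.

This paper concerns its Landau--Ginzburg version. Let $M=(\bC^\times)^n$, let $V\subseteq\bZ^n$ be a finite set containing $0$ whose convex hull has $0$ in its interior, and put
$$
W=\sum_{v\in V}a_vz^v,\qquad
\Omega_\hbar=e^{-W/\hbar}\,\frac{\dd z_1}{z_1}\wedge\cdots\wedge\frac{\dd z_n}{z_n}\qquad(\hbar>0).
$$
The parameter $\hbar$ only rescales the coefficients. When $V\setminus\{0\}$ is the set of ray generators of a toric Fano manifold, $(M,W)$ is its mirror, and the periods of $\Omega_\hbar$ are the quantum cohomology central charges of Iritani \cite{Iri}.

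\begin{conj}[{folklore, see \cite[Section~1]{Fan}}]\label{conj}
For generic coefficients, the periods of $\Omega_\hbar$ are the central charge of a stability condition on the derived Fukaya--Seidel category $\cD(W)$, whose stable objects correspond to special Lagrangians for $\Omega_\hbar$.
\end{conj}

The relevant special Lagrangians are those of finite \emph{mass} $\Mass(L)=\int_L|\Omega_\hbar|$. For $n=1$ they are the geodesics of finite length on a flat surface, and the conjecture is a theorem of Haiden, Katzarkov and Kontsevich \cite{HKK}. In particular, each form $\exp(z+e^a/z)\,\dd z/z$ gives a stability condition on $\Db(\bP^1)$. Let $\cS_n\subseteq\bC^n$ be the set of $(a_1,\ldots,a_n)$ for which at most one of the $n$ resulting stability conditions is geometric. Fan obtained one direction of the conjecture for these products.

\begin{thm}[{\cite[Theorems~1.3 and 3.1]{Fan}}]\label{thm:Fan}
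For $(\mathbf a,c)\in\cS_n\times\bC$, the periods of
$$
\Omega_{\mathbf a,c}=e^c\bigwedge_{j=1}^n\exp\Big(z_j+\frac{e^{a_j}}{z_j}\Big)\frac{\dd z_j}{z_j}
$$
are the central charge of a stability condition $\sigma_{\mathbf a,c}$ on the category mirror to $\Db((\bP^1)^n)$. Its stable objects are exactly the products of stable objects of the factors. They are represented, up to isotopy, by products of finite geodesics, which are special Lagrangian for the flat K\"ahler form.
\end{thm}

This leaves two problems: to construct special Lagrangians when $W$ does not split, as for the mirror of $\bP^2$, and to prove that special Lagrangians are stable. Our main result solves both for small $\hbar$. Write $z_j=e^{x_j+iy_j}$ and $r=|x|$, and assume from now on that $n\geq2$.

\begin{defn}\label{def}
\begin{enumerate}[label=(\alph*)]
\item $W$ is \emph{generic} if it is Morse, its values at distinct critical points have distinct imaginary parts, and it is nondegenerate in the sense of \cite{Kou}: for each proper face $\Gamma$ of the convex hull of $V$, the function $W_\Gamma=\sum_{v\in V\cap\Gamma}a_vz^v$ has no critical point in $M$.
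\item An exact K\"ahler form $\omega$ on $M$ is \emph{admissible} if, outside a compact set,
$$
\omega=\sum_{j,k}\frac{\partial^2\varphi}{\partial x_j\partial x_k}\,\dd x_j\wedge\dd y_k,\qquad\varphi=r\log r.
$$
\end{enumerate}
\end{defn}

Admissibility involves neither $W$ nor $\hbar$. For example, extend $\varphi$ from a neighborhood of infinity to a function with positive definite Hessian. The coordinates $(\nabla\varphi,y)$ then identify $(M,\omega)$ with the standard $T^*T^n$, and $\omega$ can be made flat on any prescribed compact set.

\begin{thm}[see Section~\ref{sec:main}]\label{thm:main}
Let $\omega$ be admissible and $W$ generic. For a critical point $p$, let $T_p$ be the Lefschetz thimble over $W(p)+\bR_{\geq0}$. There exists $\hbar_0>0$ such that the following hold for $0<\hbar<\hbar_0$.
\begin{enumerate}[label=(\roman*)]
\item The periods of $\Omega_\hbar$ are the central charge of a stability condition on $\cD(W)$. Its stable objects are the shifts of the $T_p$, and every semistable object is a direct sum of stable ones.
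\item Each $T_p$ is Hamiltonian isotopic to a smooth, properly embedded special Lagrangian $L_p\cong\bR^n$ of finite mass, whose phase is the Bridgeland phase of $T_p$.
\item The $L_p$ are pairwise disjoint, and every special Lagrangian cycle of finite mass is an integer combination of them.
\end{enumerate}
Thus the stable objects are in bijection with the connected graded special Lagrangian submanifolds of finite mass.
\end{thm}

During the isotopy in (ii), the end of the Lagrangian keeps $W\to\infty$ and $\arg W\to0$. This is the sense in which $L_p$ represents the object $T_p$. Part (iii) allows arbitrary singularities and assumes nothing about exactness, Floer theory or asymptotics. Its proof also shows that $\sum k_pL_p$ is the unique cycle of least mass in its homology class (Corollary~\ref{cor:mass}).

\begin{cor}\label{cor:Fano}
Let $V\setminus\{0\}$ be the set of ray generators of a toric Fano manifold, and fix an admissible $\omega$. Then Conjecture~\ref{conj} holds, with $\hbar=1$, on an open subset of $\bC^V$ whose density in the ball of radius $R$ tends to $1$ as $R\to\infty$. On this subset, the number of connected special Lagrangian submanifolds of finite mass is the Euler characteristic of the toric manifold.
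\end{cor}

\begin{rmk}
The content of Theorem~\ref{thm:main} lies in (ii) and (iii). The stability condition in (i) comes from Macr\`i's construction \cite{Mac}, and such lifts of quantum central charges are familiar from the noncommutative minimal model program \cite{Hal,KRZ}. On the geometric side, Stoppa \cite{Sto1,Sto2} constructs special Lagrangian sections of SYZ mirrors of toric manifolds through the deformed Hermitian Yang--Mills equation, which is a different regime. Lotay and Oliveira \cite{LO} prove the Thomas--Yau conjecture for circle-invariant Lagrangians in Gibbons--Hawking spaces. Kapota and Solomon \cite{KS} deduce the general correspondence from conjectures on special Lagrangian webs. We know of no earlier case of Conjecture~\ref{conj} with $n\geq2$ in which $W$ does not split, or in which the converse direction is proved.
\end{rmk}

\begin{rmk}
We outline the proof. If $\theta$ denotes the Lagrangian angle for $\bigwedge\dd z_j/z_j$, the special Lagrangian equation is
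\begin{equation}\label{eq:slag}
\Im W-\hbar\,\theta=\text{constant}.
\end{equation}
For linear $W$ on $\bC^n$ this is the equation of translating solitons \cite{JLT,Su}. Thimbles solve it at $\hbar=0$, but the perturbation is singular and the correction need not decay at infinity. An admissible metric is much shorter radially than in the other directions. This makes the gradient flow of $\log|W|$ distort lengths by less than any power of $|W|$, and a maximum principle then gives estimates uniform in $\hbar$.

For (iii) we construct a bounded vector field whose flow strictly increases the mass of every $n$-plane based outside $\bigcup L_p$. It combines the squared distance function, used for local uniqueness of minimal submanifolds by Tsai and Wang \cite{TW} (see also \cite{LS}), with a term modeled on Agmon's exponential weights. The ends of different $L_p$ can approach each other, and a Maslov index bound keeps them far enough apart.
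\end{rmk}

Our second result needs no small parameter. It answers the question in \cite[Remark~1.8(i)]{Fan}.

\begin{thm}[see Section~\ref{sec:product}]\label{thm:product}
Let $(\mathbf a,c)\in\cS_n\times\bC$, and give $M$ the flat K\"ahler form. Every special Lagrangian cycle of finite mass for $\Omega_{\mathbf a,c}$ is a finite sum of products of finite geodesics. In particular, every connected, properly embedded special Lagrangian of finite mass represents a $\sigma_{\mathbf a,c}$-stable object.
\end{thm}

\begin{rmk}
The following questions are not settled here.
\begin{enumerate}[label=(\roman*)]
\item Does Theorem~\ref{thm:main} hold for the flat K\"ahler form? For that form we lose the factor $1/\log r$ in Lemma~\ref{lem:flow}, and with it our control of the thimbles at infinity.
\item What happens to the $L_p$ as $\hbar$ grows, or when two critical values have nearly equal imaginary parts? Wall-crossing occurs there, and Theorem~\ref{thm:main} does not apply.
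\end{enumerate}
\end{rmk}

\section{Preliminaries.}

We recall what is needed about thimbles, special Lagrangian cycles and exceptional collections.

\subsection{Laurent polynomials and thimbles.}
Fix an admissible $\omega$, with metric $g$, and a generic $W=F+iG$, where $F$ and $G$ are real. Let $\zeta=x+iy$. We write $\partial$ for the vector of derivatives $\partial/\partial\zeta_j$, and $D$ for the Euclidean derivative in $(x,y)$. Until the end of Section~\ref{sec:main}, $c$ and $C$ denote positive constants independent of $\hbar$. For large $r$,
\begin{equation}\label{eq:metric}
(\varphi'')^{-1}=\beta I+(r-\beta)\,\hat x\hat x^{T},\qquad \hat x=\frac xr,\quad\beta=\frac r{1+\log r}.
\end{equation}
In particular $g\geq|\dd\zeta|^2/r$ there, so $g$ is complete. A holomorphic function $h$ satisfies
\begin{equation}\label{eq:ham}
\omega(\nabla\Re h,\cdot)=\dd\Im h,
\end{equation}
and $\nabla\Re h=(\varphi'')^{-1}\overline{\partial h}\in\bC^n$ for large $r$.

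Put $\rho=\sum_{v\in V}|z^v|\geq1$. Then $\log\rho$ is comparable to $r$ at infinity, its derivatives are bounded, and $|D^kW|\leq C_k\rho$. The following consequence of nondegeneracy is standard.

\begin{lemma}\label{lem:tame}
Outside a compact set, $|\partial W|\geq c\rho$.
\end{lemma}
\begin{proof}
Suppose that $|\partial W|/\rho\to0$ along a divergent sequence. A subsequence of the points $[z^v]_{v\in V}$ converges to a boundary point of the projective toric variety of $V$. Thus there are a proper face $\Gamma$, a point $w\in M$ and $t\neq0$ such that $z^v/\rho$ tends to $tw^v$ for $v\in\Gamma$, and to $0$ otherwise. Then $\partial W_\Gamma(w)=0$, a contradiction.
\end{proof}

Hence there are finitely many critical points. The thimble $T_p$ is the unstable manifold of $p$ for $\nabla F$. It is a Lagrangian copy of $\bR^n$ on which $G=G(p)$. This level set of $G$ contains no other critical point, and $|\nabla F|$ is bounded below at infinity. So $T_p$ is properly embedded, and the regular levels of $F|_{T_p}$ are spheres. The Hessian of $F$ at $p$ is positive definite on the tangent space of $T_p$ and negative definite on its normal space.

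\subsection{Special Lagrangian cycles.}\label{sec:cycles}
Define $\psi$ by requiring that $|\dd\zeta_1\wedge\cdots\wedge\dd\zeta_n|=e^{-\psi}$ on orthonormal Lagrangian frames, and put $f=F/\hbar+\psi$. For large $r$ we have $\psi=\frac12\log\det\varphi''$.

A \emph{cycle} $\Gamma$ is a locally integral $n$-current without boundary in $M$, for example a properly immersed oriented submanifold. Its \emph{mass} $\Mass(\Gamma)$ is the total mass of the measure $\mu_\Gamma=e^{-f}\|\Gamma\|$. It is \emph{special Lagrangian of phase $\phi$} if almost every oriented tangent plane is Lagrangian and $e^{-i\pi\phi}\Omega_\hbar$ is positive on it.

For a vector field $X$ and a real $n$-plane $\Pi$, put
$$
\Div_\Pi X=\tr_\Pi\nabla X-\langle\nabla f,X\rangle.
$$
A cycle is \emph{stationary} if
\begin{equation}\label{eq:stationary}
\int\Div_{T\Gamma}X\,\dd\mu_\Gamma=0
\end{equation}
for all compactly supported smooth $X$. For a submanifold this says that its mean curvature vector is $-(\nabla f)^\perp$. Special Lagrangian cycles are calibrated in the metric $e^{-2f/n}g$, hence stationary \cite{HL}.

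If $\Gamma$ is stationary of finite mass, then \eqref{eq:stationary} also holds for every bounded smooth $X$ such that $\Div_{T\Gamma}X$ is bounded or nonnegative. Indeed, completeness provides compactly supported cutoff functions increasing to $1$ whose gradients tend to $0$ uniformly.

\subsection{Stability conditions from thimbles.}
We take $\cD(W)$ to be the derived category, over $\bC$, of the directed $A_\infty$-category of the thimbles \cite{Sei}, graded using $\bigwedge\dd\zeta_j$. A grading $\theta$ for this form gives the grading $\theta-G/\hbar$ for $\Omega_\hbar$. We use the sign conventions of \cite{Joy}, in which $[1]$ adds $\pi$ to the grading. The $T_p$ then form a full exceptional collection with finite-dimensional total morphism spaces, and
\begin{equation}\label{eq:order}
\Hom^*(T_p,T_{p'})=0\quad\text{if }G(p)<G(p').
\end{equation}
(The opposite convention gives the opposite category.) The Grothendieck group is free on the $T_p$ and is identified with $H_n(M,\{F\gg0\};\bZ)$.

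\begin{lemma}[{cf.\ \cite[Section~3.3]{Mac}, \cite[Proposition~A.1]{Fan}}]\label{lem:Macri}
Let $E_1,\ldots,E_N$ be a full exceptional collection with $\Hom^k(E_i,E_j)=0$ for all $k<-k_0$. Let $m_i>0$, and let $\phi_j-\phi_i>k_0+2$ for $i<j$. There is a stability condition in which $E_i$ is stable of phase $\phi_i$ and mass $m_i$, and every semistable object is a direct sum of shifts of the $E_i$.
\end{lemma}
\begin{proof}
Choose integers $k_i$ with $\phi_i+k_i\in(0,1]$. For $i<j$ we have $k_i-k_j>k_0+1$, so $\Hom^{\leq1}(E_i[k_i],E_j[k_j])=0$ whenever $i\neq j$. By \cite[Section~3.3]{Mac}, the vanishing in degrees $\leq0$ implies that the $E_i[k_i]$ generate under extensions the heart of a bounded t-structure. The vanishing in degree $1$ makes this heart semisimple. The prescribed central charges give a stability function on it, and the remaining assertions, including the support property, are immediate.
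\end{proof}

\section{Proof of Theorem~\ref{thm:main}.}\label{sec:main}

In Section~\ref{sec:chart} we construct a symplectic neighborhood of each thimble with controlled geometry. We solve \eqref{eq:slag} in it in Section~\ref{sec:exist}, classify stationary cycles in Section~\ref{sec:unique}, and conclude in Section~\ref{sec:end}.

We write $Q\prec\rho^a$ if for every $\eta>0$ there is a constant $C_\eta$, independent of $\hbar$, with $Q\leq C_\eta\rho^{a+\eta}$. The metric $g$, its inverse, $\psi$ and all their derivatives are bounded by powers of $1+r$, so they are $\prec1$. In such estimates we may therefore use either $g$ or the Euclidean metric. By \eqref{eq:metric} and Lemma~\ref{lem:tame},
\begin{equation}\label{eq:F}
|\nabla^kF|\prec\rho,\qquad|\nabla F|_g\geq c\rho\ \text{ outside any fixed neighborhood of the critical points.}
\end{equation}

\subsection{Thimbles at infinity.}\label{sec:chart}
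Fix a critical point $p$, and put
$$
T=T_p,\qquad W_p=W-W(p),\qquad Y_p=\nabla\log|W_p|,\qquad\cR_K=\{\rho\leq K|W_p|\}.
$$

\begin{lemma}\label{lem:flow}
\begin{enumerate}[label=(\alph*)]
\item For each $K$, on the part of $\cR_K$ where $r$ is large, we have in Euclidean norms
$$
|Y_p|\leq Cr,\qquad|D^kY_p|\leq\frac{C_kr}{\log r}\quad(k\geq1),\qquad Y_p\log|W_p|\geq cr.
$$
\item There are $K_0$ and $r_0$ such that $\rho/|W_p|$ strictly decreases along $Y_p$ wherever $r\geq r_0$ and $K_0\leq\rho/|W_p|<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Changing $a_0$, we may assume $W_p=W$. Since $\langle v,x\rangle=\log|z^v|$,
$$
x\cdot\partial W=W\log\rho+E,\qquad E=\sum_va_vz^v\log\frac{|z^v|}\rho.
$$
The function $t\log t$ is bounded on $[0,1]$, and the derivatives of $\log(|z^v|/\rho)$ are bounded. Hence $|D^kE|\leq C_k\rho$ for all $k\geq0$. Likewise $x\cdot D_x\log\rho=\log\rho+e$ with $e$ bounded. By \eqref{eq:metric},
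\begin{align*}
Y_p&=\beta\,\overline{\partial\log W}+(1-\beta/r)\,\hat x\,\big(\log\rho+\overline{E/W}\big),\\
Y_p\log|W|&=\beta|\partial\log W|^2+\frac{r-\beta}{r^2}\big|\log\rho+E/W\big|^2.
\end{align*}
On $\cR_K$, the functions $\partial\log W$ and $E/W$ are bounded with all their derivatives. The derivatives of $(1-\beta/r)\hat x\log\rho$ are also bounded. This gives (a).

For (b), let $t=\rho/|W|\geq1$. Then $ct\leq|\partial\log W|\leq Ct$ by Lemma~\ref{lem:tame}, and $|E/W|\leq Ct$. Therefore
\begin{align*}
Y_p\log\frac{|W|}\rho&=\beta\Re\big[\overline{\partial\log W}\cdot(\partial\log W-D_x\log\rho)\big]
+\frac{r-\beta}{r^2}\Re\big[(\log\rho+\overline{E/W})(E/W-e)\big]\\
&\geq\beta(ct^2-Ct)-Ct.
\end{align*}
As $\beta\geq1$, this is positive for large $t$.
\end{proof}

We give $T^*T$ the symplectic form $\sum\dd q_j\wedge\dd\xi_j$.

\begin{lemma}\label{lem:chart}
There exist a metric $h$ on $T$, equal to $g|_T$ near $p$ and with a cylindrical end $[0,\infty)_\sigma\times S$, a number $0<\delta<1$, and a proper symplectic embedding
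$$
\Psi\colon\cU=\{(q,\xi)\in T^*T:|\xi|_h\leq\delta\}\longrightarrow M
$$
extending the inclusion of $T$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Over the end, $\Psi_*\partial_\sigma=Y_p$ and $\arg W_p\circ\Psi=\xi_\sigma$.
\item Over the end, $\Psi$ takes values in some $\cR_K$, and $\rho\circ\Psi\geq ce^\sigma$.
\item All derivatives of $\Psi$, and the inverse of its differential, are $\prec1$, where $\rho$ is evaluated at the image point.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $Y_p$ is tangent to $T$. By Lemma~\ref{lem:flow}(b), $\rho/|W_p|$ is bounded on $T\cap\{W_p\geq1\}$. Fix $K\geq K_0$ larger than this bound. For large $R$, the set $\cR_K\cap\{|W_p|\geq R/2\}$ is forward invariant under the flow $\Phi_\sigma$ of $Y_p$, and $Y_p\log|W_p|\geq1$ on it. The flow exists there for all positive times, as $|Y_p|\leq Cr$. This set is a neighborhood of the sphere $S=T\cap\{W_p=R\}$.

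The sphere $S$ is Lagrangian in the fiber $W_p^{-1}(R)$. Choose a Weinstein neighborhood of it in this fiber, and move it by symplectic parallel transport over the arc $Re^{i\alpha}$, with $|\alpha|$ small. This gives an embedding $j(\alpha,m)$ into $\{|W_p|=R\}$, for $m$ near the zero section of $T^*S$. Parallel transport follows the characteristics of this hypersurface, so $j^*\omega=\omega_{T^*S}$. Put $\Psi(\sigma,\alpha,m)=\Phi_\sigma(j(\alpha,m))$. By \eqref{eq:ham}, $Y_p$ is the Hamiltonian vector field of $\arg W_p$. Hence
$$
\Psi^*\omega=\dd\sigma\wedge\dd\alpha+\omega_{T^*S},\qquad\arg W_p\circ\Psi=\alpha,
$$
and we set $\xi_\sigma=\alpha$. The map $\Psi$ is injective because $|W_p|$ increases along the flow. The relative form of Weinstein's theorem extends it over the remaining compact part of $T$, after shrinking $\delta$. Since $|W_p|\geq Re^\sigma$ over the end, the extension is injective for small $\delta$, is proper, and satisfies (a) and (b).

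Along any of these trajectories, Lemma~\ref{lem:flow}(a) gives
\begin{equation}\label{eq:distortion}
\int_0^\sigma|DY_p|\,\dd s\leq\int_0^\sigma\frac C{\log r}\,\dd\log|W_p|\leq\eta\log\rho+C_\eta
\end{equation}
for every $\eta>0$, with $\rho$ evaluated at the endpoint. So $|D\Phi_\sigma|$ and $|(D\Phi_\sigma)^{-1}|$ are $\prec1$. Each higher derivative of $\Phi_\sigma$ solves the linearized equation, with a source which is a polynomial in the lower derivatives and the $D^kY_p$. Since $\sigma\prec1$, and $\rho$ is comparable to the increasing function $|W_p|$, induction and variation of constants show that these derivatives are $\prec1$ too. Derivatives in $\sigma$ are handled by $\partial_\sigma\Psi=Y_p\circ\Psi$. This proves (c).
\end{proof}

\subsection{Stable implies special Lagrangian.}\label{sec:exist}
In this subsection we identify $\cU$ with its image. Norms and covariant derivatives on $T$ refer to $h$. We look for $L_p$ as the graph of $\dd u$, with $u\colon T\to\bR$.

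The tangent plane of this graph over $q$ depends only on $\xi=\dd u_q$ and $A=\nabla^2u_q$. Write its Lagrangian angle, for $\bigwedge\dd\zeta_j$, as $\theta_p+\Theta(q,\xi,A)$, where $\theta_p$ is a constant and $\Theta$ is a smooth real function with $\Theta(p,0,0)=0$. The derivative $\partial_A\Theta$ is the inverse of the metric that $g$ induces on this plane, regarded as a metric on $T_qT$. So $\partial_A\Theta$ is positive definite.

We restrict to $|A|\leq1$. By Lemma~\ref{lem:chart}(c), the derivatives of $\Theta$ and the inverse of $\partial_A\Theta$ are $\prec1$. Integrating in $\sigma$ gives $|\Theta|\prec1$ as well.

Choose a smooth function $\kappa>0$ on $\cU$, equal to $1$ near $(p,0)$ and to $\xi_\sigma/(|W_p|\sin\xi_\sigma)$ over the end. Put $H=\kappa\,(G-G(p))$ and $P=\kappa\,\Theta$. Equation \eqref{eq:slag} becomes
\begin{equation}\label{eq:u}
H(q,\dd u)-\hbar P(q,\dd u,\nabla^2u)-\lambda\,\kappa(q,\dd u)=0,\qquad\lambda\in\bR.
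\end{equation}
We will use three properties of this equation.
\begin{enumerate}[label=(P\arabic*)]
\item $H(q,0)=0$ everywhere, and $H=\xi_\sigma$ over the end.
\item By \eqref{eq:ham}, the vector field $b=\partial_\xi H(q,0)$ is $\kappa$ times the $g$-gradient of $F$. It vanishes only at $p$, where $\nabla b$ is symmetric and positive definite, and it equals $\partial_\sigma$ on the end.
\item $P$, $\kappa$ and each of their derivatives are $O(\rho^{-7/8})$, while $\partial_AP\geq c\rho^{-9/8}$.
\end{enumerate}

We first solve a regularized equation, with a parameter $\varepsilon>0$:
\begin{equation}\label{eq:reg}
\varepsilon u-\varepsilon^2\Delta u+H(q,\dd u)-\hbar P(q,\dd u,\nabla^2u)-\lambda\,\kappa(q,\dd u)=0,\qquad u(p)=0.
\end{equation}
Let $C_b^\infty$ be the space of functions on $T$ that are bounded with all their derivatives, and put $\|u\|=\sup_T(|\nabla u|+|\nabla^2u|+|\nabla^3u|)$.

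\begin{prop}\label{prop:apriori}
There are $0<\delta_1<\delta/2$ and $C_1\geq1$ with the following property. Let $0<\varepsilon\leq\delta_1$ and $0\leq\hbar\leq\delta_1$. Every solution $(u,\lambda)\in C_b^\infty\times\bR$ of \eqref{eq:reg} with $\|u\|\leq\delta_1$ satisfies $\|u\|+|\lambda|\leq C_1\hbar$.
\end{prop}
\begin{proof}
The constants below are independent of $\delta_1$ and $\varepsilon$. We have $H(p,\xi)=O(|\xi|^2)$ and $P(p,0,0)=0$. Evaluating \eqref{eq:reg} at $p$ therefore gives
\begin{equation}\label{eq:lambda}
|\lambda|\leq C\delta_1\|u\|.
\end{equation}

\medskip\noindent\textbf{The weight.}
Let $U=(\nabla u,\nabla^2u,\nabla^3u)$. Commuting derivatives, we can write
$$
\nabla^j(\nabla_bu)=\nabla_b\nabla^ju+(\cM U)_j,\qquad j=1,2,3,
$$
where $\cM$ is a block triangular endomorphism independent of $u$. It vanishes on the end, where $b$ is parallel. Its diagonal blocks act by $\nabla b$ on each tensor slot, so they are positive definite at $p$. Rescale the inner products on the three components of $U$ by suitable constants. Then $\langle\cM U,U\rangle\geq c|U|^2$ on a neighborhood $O$ of $p$.

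Extend $\sigma$ to $T\setminus\{p\}$ by $\nabla_b\sigma=1$. Choose a smooth positive nonincreasing function $\tau$ of $\sigma$ which is constant near $p$, has negative derivative outside a compact subset of $O$, and equals $e^{-\sigma/2}$ on the end. For a large constant $k$ and some $c_0>0$,
\begin{equation}\label{eq:positive}
2\langle\cM U,U\rangle-k(\nabla_b\tau)|U|^2\geq2c_0\tau|U|^2\quad\text{on all of }T.
\end{equation}
The weight $w=e^{k\tau}$ is bounded, $w\geq1$, and $|\nabla w|+|\nabla^2w|\leq C\tau$. By Lemma~\ref{lem:chart}(b), $\rho^{-1/2}\leq C\tau$ on $\cU$.

\medskip\noindent\textbf{The differentiated equation.}
Evaluate $\rho$, $H$, $P$ and $\kappa$ along $u$, and put
$$
\mathsf a=\varepsilon^2h^{-1}+\hbar\,\partial_AP,\qquad B=\partial_\xi H-\lambda\,\partial_\xi\kappa,\qquad\cL=\nabla_B-\mathsf a^{ij}\nabla_i\nabla_j.
$$
Differentiating \eqref{eq:reg} once, twice and three times gives $(\cL+\varepsilon+\cM)U=\cE$, where
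\begin{equation}\label{eq:error}
|\cE|\leq C\tau\big(\hbar+|\lambda|+\delta_1|U|\big)+C\varepsilon^2|U|+C\hbar\rho^{-7/8}|\nabla U|.
\end{equation}
To see this, consider each term. By (P1), the part of $H$ that is nonlinear in $\xi$ contributes $O(|U|^2)$, and only over a compact set. Commuting derivatives with $\Delta$ contributes $O(\varepsilon^2|U|)$. By (P3), $\lambda\kappa$ contributes $O(|\lambda|\rho^{-7/8})$. Finally, apart from the principal part, the derivatives of $\hbar P$ contain at most four derivatives of $u$, and $\nabla^4u$ occurs at most linearly. They contribute $O(\hbar\rho^{-7/8}(1+|\nabla U|))$.

\medskip\noindent\textbf{The maximum principle.}
For $Q=w|U|^2$ we have
$$
\cL Q=2w\langle\cL U,U\rangle+|U|^2\cL w-2w\,\mathsf a(\nabla U,\nabla U)-4\mathsf a^{ij}\nabla_iw\,\langle\nabla_jU,U\rangle.
$$
Since $|\mathsf a|+|B-b|\leq C\delta_1$, we have $\cL w=kw\nabla_b\tau+O(\delta_1\tau)$, and the last term is at most $w\,\mathsf a(\nabla U,\nabla U)+C\delta_1\tau Q$. By (P3), the last term of \eqref{eq:error} contributes at most
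$$
Cw\hbar\rho^{-7/8}|\nabla U||U|\leq w\,\mathsf a(\nabla U,\nabla U)+C\hbar\rho^{-5/8}Q\leq w\,\mathsf a(\nabla U,\nabla U)+C\delta_1\tau Q.
$$
For small $\delta_1$, these estimates and \eqref{eq:positive} give
$$
\cL Q\leq-\varepsilon Q-c_0\tau Q+C\tau(\hbar+|\lambda|)\sqrt Q.
$$
The function $Q$ and the coefficients of $\cL$ are bounded. Maximizing $Q$ minus small multiples of a function equal to $\sigma$ on the end, we find a sequence of points along which $Q\to\sup Q$ and $\liminf\cL Q\geq0$. If $c_0\sup\sqrt Q>C(\hbar+|\lambda|)$, then eventually $\cL Q\leq-\varepsilon Q$ along this sequence, which is impossible. Thus $\|u\|\leq C(\hbar+|\lambda|)$, and \eqref{eq:lambda} finishes the proof.
\end{proof}

\begin{prop}\label{prop:exist}
For small $\hbar>0$, equation \eqref{eq:u} has a smooth solution with $\|u\|+|\lambda|\leq C_1\hbar$. The graph $L_p$ of $\dd u$ is a properly embedded special Lagrangian of finite mass. It is Hamiltonian isotopic to $T_p$, its second fundamental form satisfies $|\II|\prec1$, and
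\begin{equation}\label{eq:phase}
\int_{T_p}\Omega_\hbar=\Mass(L_p)\,e^{i\pi\phi_p},\qquad\pi\phi_p=\theta_p-\frac{G(p)+\lambda}\hbar=-\frac{G(p)}\hbar+O(1),
\end{equation}
where $\phi_p$ is the phase of $L_p$.
\end{prop}
\begin{proof}
Fix $0<\varepsilon\leq\delta_1$. Let $I\subseteq[0,\delta_1/(2C_1)]$ be the set of $\hbar$ for which \eqref{eq:reg} has a solution in $C_b^\infty\times\bR$ with $\|u\|\leq\delta_1$. It contains $0$, and by Proposition~\ref{prop:apriori} all these solutions have $\|u\|\leq\delta_1/2$.

The set $I$ is closed. Indeed, the equation gives $|u|\leq C/\varepsilon$, so the solutions are bounded in $C^3$. The equation is uniformly elliptic, so interior Schauder estimates \cite{GT} bound all their derivatives, and the Arzel\`a--Ascoli theorem applies.

To see that $I$ is open, consider the linearization $\cL'=\varepsilon+\nabla_{B'}-\mathsf a^{ij}\nabla_i\nabla_j$ in $u$. It is uniformly elliptic, its coefficients have bounded derivatives, and its zeroth order term is positive. The maximum principle, Dirichlet problems on an exhaustion and Schauder estimates show that it is an isomorphism $C_b^{3,1/2}\to C_b^{1,1/2}$ of uniform H\"older spaces. Since $\kappa>0$, the maximum principle also gives $(\cL'^{-1}\kappa)(p)>0$. So the full linearization
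$$
(\dot u,\dot\lambda)\longmapsto(\cL'\dot u-\dot\lambda\kappa,\ \dot u(p))
$$
is an isomorphism. The implicit function theorem and Schauder estimates show that $I$ is open. Hence $I$ is the whole interval.

Now fix $\hbar>0$ in $I$ and let $\varepsilon\to0$. As $u(p)=0$ and $\|u\|+|\lambda|\leq C_1\hbar$, a subsequence converges in $C^2_{\mathrm{loc}}$ to a $C^{2,1}$ solution of \eqref{eq:u}. This equation is elliptic, so the limit is smooth, and it satisfies the same bound. Lemma~\ref{lem:chart} shows that $L_p$ is properly embedded and that $|\II|\prec1$.

On the end, \eqref{eq:u} reads $\partial_\sigma u=\hbar P+\lambda\kappa=O(e^{-\sigma/2})$, so $u$ is bounded. The Hamiltonian $-u(q)$, cut off in $|\xi|$, therefore has a complete flow. This flow carries $T_p$ to $L_p$ through the graphs of $s\,\dd u$, $0\leq s\leq1$. On their ends we have $\arg W_p=s\,\partial_\sigma u\to0$ and $\Re W_p\geq c\rho$, while their volume elements are $\prec1$. So $L_p$ has finite mass, and Stokes' theorem gives $\int_{T_p}\Omega_\hbar=\int_{L_p}\Omega_\hbar$. The formula for $\phi_p$ is a rearrangement of \eqref{eq:u}.
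\end{proof}

\subsection{Special Lagrangian implies stable.}\label{sec:unique}
Put $\nu=(1+|\nabla F|_g^2)^{1/2}$. By \eqref{eq:F}, $\nu\geq c\rho$ and the derivatives of $\log\nu$ are $\prec1$. We first separate the $L_p$ from each other.

\begin{lemma}\label{lem:separate}
For small $\hbar$, all $p\neq p'$ and all $m\in L_p$, we have $\dist_g(m,L_{p'})\geq c/\nu(m)$.
\end{lemma}
\begin{proof}
On a fixed compact set this holds because $L_p$ and $L_{p'}$ converge to the disjoint thimbles as $\hbar\to0$. So assume $|W_p(m)|\geq R_1$, for a large constant $R_1$ independent of $\hbar$, and let $m'\in L_{p'}$ satisfy $\dist_g(m,m')\leq1/\nu(m)$. The Euclidean distance $|m-m'|$ is then at most $|W_p(m)|^{-1/2}$. We claim that
\begin{equation}\label{eq:Maslov}
|\theta_{L_p}(m)-\theta_{L_{p'}}(m')|\leq C,
\end{equation}
where $\theta_{L_p}=\theta_p+\Theta$ is the grading of $L_p$. Granting this, \eqref{eq:u} gives
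$$
|G(m)-G(m')|\geq|G(p)-G(p')|-C\hbar\geq c.
$$
Since $|\nabla G|_g\leq C\nu(m)$ on the ball of radius $1/\nu(m)$ about $m$, the lemma follows.

To prove the claim, let $\gamma(s)$ and $\gamma'(s)$ be the trajectories of $Y_p$ and $Y_{p'}$ with $\gamma(0)=m$ and $\gamma'(0)=m'$. Put $\varrho(s)=|W_p(\gamma(s))|$, and define $s_1\leq0$ by $\varrho(s_1)=R_1$. We first check that
\begin{equation}\label{eq:close}
|\gamma(s)-\gamma'(s)|\leq\varrho(s)^{-1/2}\qquad(s_1\leq s\leq0).
\end{equation}
While this holds, the segment between the two points lies in $\cR_{2K}$. There, $\log|W_p/W_{p'}|$ and its derivatives are $O(1/\rho)$, so $Y_p-Y_{p'}$ and its derivatives are $O(r/\rho)$. By Lemma~\ref{lem:flow}(a),
$$
\Big|\frac{\dd}{\dd s}(\gamma-\gamma')\Big|\leq\frac{Cr}{\log r}\varrho^{-1/2}+Cr\varrho^{-1},\qquad-\frac{\dd}{\dd s}\varrho^{-1/2}\geq cr\varrho^{-1/2}.
$$
For large $R_1$ the second quantity exceeds the first, so \eqref{eq:close} persists as $s$ decreases to $s_1$.

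Let $U(s),U'(s)\in\mathrm{Sp}(2n,\bR)$ be the linearized flows along $\gamma$ and $\gamma'$ from time $s_1$, written in the unitary frame $(\varphi'')^{-1/2}\partial_x$. They satisfy $\dot U=\mathcal AU$ and $\dot U'=\mathcal A'U'$, and the preceding estimates give $|\mathcal A-\mathcal A'|\prec\rho^{-1/2}$. Also $|U^{\pm1}|\prec1$ by \eqref{eq:distortion}. The path $\Gamma=U^{-1}U'$ therefore satisfies
$$
\dot\Gamma=U^{-1}(\mathcal A'-\mathcal A)U\,\Gamma,\qquad|\dot\Gamma|\leq C\varrho^{-1/4}|\Gamma|.
$$
Since $\varrho\geq R_1e^{s-s_1}$, the length of $\Gamma$ is bounded by a constant.

In the charts of Lemma~\ref{lem:chart}, both flows are translations in $\sigma$, which preserve the conditions $|\xi|\leq\delta$ and $|A|\leq1$. Transport the graded planes $T_mL_p$ and $T_{m'}L_{p'}$ back to time $s_1$. Their gradings there are values of the functions $\theta_p+\Theta$ and $\theta_{p'}+\Theta$ of the two charts on fixed compact sets, so they are bounded. By Lemma~\ref{lem:angle}, the changes of the two gradings between times $s_1$ and $0$ differ by a bounded amount. This proves \eqref{eq:Maslov}.
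\end{proof}

From here on all norms refer to $g$. Let $d$ be the distance to $\mathbf L=\bigcup_pL_p$, and put $\ell=c_*/\nu$ for a constant $c_*>0$.

\begin{lemma}\label{lem:tube}
If $c_*$ is small enough, independently of $\hbar$, then each point of $\{d<2\ell\}$ has a unique nearest point on $\mathbf L$. On this set $d^2$ is smooth and $|\nabla^2d^2|\leq C$.
\end{lemma}
\begin{proof}
Let $m\in L_p$, and note that $\ell\leq Cc_*/\rho$. By Lemma~\ref{lem:separate}, the ball of radius $10\ell(m)$ about $m$ misses every other $L_{p'}$. The graph of $\dd u$ lies in $\{|\xi|\leq\delta/2\}$. So by Lemma~\ref{lem:chart}(c), a path from $m$ of length at most $10\ell(m)$ lifts to a path in $\cU$ of length at most $Cc_*\rho^{-3/4}$. If the path ends on $L_p$, its lift ends on the graph, because $\Psi$ is injective. Projecting the lift to the graph, we see that the endpoints are at distance at most $Cc_*\rho^{-1/2}$ within $L_p$. Since $|\II|\prec1$, the intrinsic ball of that radius is a graph of slope $O(c_*)$ over $T_mL_p$.

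Now rescale lengths by $1/\ell(m)$. On the ball of radius $10$, the metric is $O(c_*)$-close to Euclidean in $C^3$, the function $\ell/\ell(m)$ is $O(c_*)$-close to $1$, and $\mathbf L$ is a single graph with slope and curvature $O(c_*)$. The assertions follow.
\end{proof}

\begin{prop}\label{prop:field}
For small $\hbar$ there is a bounded smooth vector field $X$ on $M$ such that, for every real $n$-plane $\Pi$, we have $\Div_\Pi X\geq0$, with strict inequality outside $\mathbf L$.
\end{prop}
\begin{proof}
Choose a smooth nondecreasing function $\chi$ with $\chi(t)=t$ for $t\leq\frac12$ and $\chi(t)=1$ for $t\geq\frac32$. For a constant $0<\varepsilon_0\leq\frac12$ to be fixed below, put
$$
\Xi=\ell^2\,\chi\Big(\frac{d^2}{2\ell^2}\Big),\qquad X=\nabla\Xi-\frac{\varepsilon_0}\hbar\,\Xi\,\nabla F.
$$
By Lemma~\ref{lem:tube}, $\Xi$ is smooth, with $\Xi\leq\ell^2$, $|\nabla\Xi|\leq C\ell$ and $|\nabla^2\Xi|\leq C$. In particular $X$ is bounded. Writing $\pr_\Pi$ for orthogonal projection, we have
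\begin{equation}\label{eq:Div}
\Div_\Pi X=\Div_\Pi\nabla\Xi+\frac{\varepsilon_0}\hbar\left[\Xi\Big(\frac{|\nabla F|^2}\hbar+\langle\nabla\psi,\nabla F\rangle-\tr_\Pi\nabla^2F\Big)-\langle\pr_\Pi\nabla\Xi,\nabla F\rangle\right].
\end{equation}

\medskip\noindent\textbf{Case 1: $d\geq\ell$.}
Every critical point lies within $C\hbar$ of $\mathbf L$. So for small $\hbar$ this region avoids a fixed neighborhood of the critical points, and $c\leq\ell|\nabla F|\leq C$ on it. Also $\Xi\geq\ell^2/2$. By \eqref{eq:F} and \eqref{eq:Div},
$$
\Div_\Pi X\geq c\,\varepsilon_0\hbar^{-2}-C\hbar^{-1},
$$
which is positive for small $\hbar$ once $\varepsilon_0$ is fixed.

\medskip\noindent\textbf{Case 2: $d\leq\ell$.}
Here $\Xi=d^2/2$, and by continuity we may assume $d>0$. Let $\nn$ be the unit tangent of the geodesic from the nearest point $m_0\in\mathbf L$ to the given point $m$. Identify tangent spaces along it by parallel transport, and let $\pr^\perp$ be the projection to the normal space of $\mathbf L$ at $m_0$. The Jacobi equation gives
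$$
\nabla^2\Xi=\pr^\perp-d\,\langle\II,\nn\rangle+O(\Lambda d^2),
$$
where $\Lambda\prec1$ bounds $|\II|^2$, the curvature of $g$ and $|\nabla^2\psi|$ along the geodesic.

Put $e^2=\tr_\Pi\pr^\perp$, with $e\geq0$. The compression of $\pr_\Pi$ to $T_{m_0}\mathbf L$ is the identity minus a nonnegative operator of trace $e^2$. Since $\mathbf L$ has mean curvature $-(\nabla f)^\perp$,
$$
\tr_\Pi\langle\II,\nn\rangle=-\langle\nabla f,\nn\rangle(m_0)+O(|\II|e^2).
$$
Moreover $d\,|\II|=O(c_*)$. For small $c_*$, the mean value theorem therefore gives a point $m_1$ on the geodesic with
$$
\Div_\Pi\nabla\Xi\geq\tfrac12e^2-\frac{d^2}\hbar\nabla^2F(\nn,\nn)(m_1)-C\Lambda d^2.
$$
We also have $|\pr_\Pi\nabla\Xi|\leq de$, so
$$
\frac{\varepsilon_0}\hbar\big|\langle\pr_\Pi\nabla\Xi,\nabla F\rangle\big|\leq\tfrac12e^2+\frac{\varepsilon_0^2d^2|\nabla F|^2}{2\hbar^2}.
$$
Substituting into \eqref{eq:Div} and using $\varepsilon_0\leq\frac12$, we obtain
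\begin{equation}\label{eq:final}
\frac\hbar{d^2}\Div_\Pi X\geq\frac{\varepsilon_0|\nabla F|^2}{4\hbar}-\nabla^2F(\nn,\nn)(m_1)-C\varepsilon_0\big(|\nabla^2F|+|\nabla\psi||\nabla F|\big)-C\hbar\Lambda.
\end{equation}

Suppose that $m$ lies in a sufficiently small fixed neighborhood of a critical point $p$. For small $\hbar$, the point $m_1$ is close to $p$, and $\nn$ is close to the normal space of $T_p$ at $p$. Hence $-\nabla^2F(\nn,\nn)(m_1)\geq c$. Fix $\varepsilon_0$ so small that the third term of \eqref{eq:final} is at least $-c/2$ on these neighborhoods. The right side is then positive there for small $\hbar$. Outside these neighborhoods, the first term is at least $c\varepsilon_0\rho^2/\hbar$ and the others are $\prec\rho$ in absolute value. So the right side is again positive for small $\hbar$.
\end{proof}

\begin{cor}\label{cor:rigid}
For small $\hbar$, every stationary cycle of finite mass equals $\sum k_pL_p$ for some integers $k_p$.
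\end{cor}
\begin{proof}
By Section~\ref{sec:cycles}, identity \eqref{eq:stationary} holds for the field of Proposition~\ref{prop:field}. So the cycle is supported on $\mathbf L$. The $L_p$ are disjoint, connected and properly embedded, and the constancy theorem \cite{Sim} applies.
\end{proof}

\subsection{Conclusion.}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Order the thimbles by decreasing $G(p)$. By \eqref{eq:order} they form a full exceptional collection, and the degrees of their morphisms do not depend on $\hbar$. By \eqref{eq:phase}, the $\phi_p$ increase in this order, with gaps tending to infinity as $\hbar\to0$. Apply Lemma~\ref{lem:Macri} with phases $\phi_p$ and masses $\Mass(L_p)$. By \eqref{eq:phase}, the resulting central charge is integration of $\Omega_\hbar$. This proves (i), and Proposition~\ref{prop:exist} gives (ii). Part (iii) follows from Lemma~\ref{lem:separate} and Corollary~\ref{cor:rigid}.
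\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Fano}]
The nondegenerate Morse polynomials contain a Zariski open dense subset of $\bC^V$. They have $n!\operatorname{Vol}(\operatorname{Conv}V)$ critical points \cite{Kou}, which is the Euler characteristic of the toric Fano manifold. Locally the critical values are holomorphic in the coefficients, with $\partial W(p)/\partial a_v=p^v$. Since $V$ generates $\bZ^n$, the difference of two of them is nonconstant. So the generic polynomials form an open cone of full measure.

The constant $\hbar_0$ is locally uniform on this cone. Indeed, our estimates depend on $W$ through the size of its coefficients, the constants of Lemma~\ref{lem:tame}, the differences $G(p)-G(p')$, and data on a fixed compact set. The proof of Lemma~\ref{lem:tame} applies equally to a convergent sequence of polynomials. The critical points and compact parts of the thimbles vary smoothly with $W$, and their charts can be chosen to do so. We may therefore take $\hbar_0$ continuous. The set of all $W/\hbar$, with $W$ generic of unit norm and $\hbar<\hbar_0(W)$, is then open, and it has density one by dominated convergence.
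\end{proof}

The classification also determines the cycles of least mass. Let $T_p^\vee$ be the thimble of $-W$ at $p$. In its chart from Lemma~\ref{lem:chart}, choose a Thom form $\vartheta_p$ which is translation invariant over the end. Then $|\vartheta_p|\prec1$, and $F\leq C-c\rho$ on its support. So $e^f|\vartheta_p|\to0$ at infinity, and $k_p(\Gamma)=\int_\Gamma\vartheta_p$ is defined for every cycle of finite mass. With suitable orientations,
$$
k_p(L_{p'})=T_{p'}\cdot T_p^\vee=\delta_{pp'}.
$$
Thus the $k_p(\Gamma)$ are the coordinates of the class of $\Gamma$ in the basis of thimbles.

\begin{cor}\label{cor:mass}
For small $\hbar$ and any integers $k_p$, the cycle $\sum k_pL_p$ is the unique cycle of least mass with coordinates $k_p$. Its mass is $\sum|k_p|\,\big|\int_{T_p}\Omega_\hbar\big|$.
\end{cor}
\begin{proof}
By the compactness theorem for integral currents \cite{Sim}, a minimizing sequence has a convergent subsequence. Mass is lower semicontinuous, and the coordinates pass to the limit because $e^f|\vartheta_p|\to0$. So a minimizer exists. Compactly supported isotopies preserve the coordinates, so every minimizer is stationary. Now apply Corollary~\ref{cor:rigid} and \eqref{eq:phase}.
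\end{proof}

\section{The converse in the product case.}\label{sec:product}

We now prove Theorem~\ref{thm:product}. The key observation is that a special Lagrangian in a product of curves projects to a stationary one-dimensional varifold in each factor. Here $g$ is the flat metric $|\dd\zeta|^2$. It is complete, so Section~\ref{sec:cycles} applies with
$$
f=-\Re c+\sum_jf_j,\qquad f_j=-\Re(z_j+e^{a_j}/z_j).
$$

\subsection{The core of a flat surface.}
Let $\Sigma_a$ be $\bC^\times$ with the flat metric $|\exp(z+e^a/z)\,\dd z/z|^2$. We use the following results of \cite[Sections~2, 5 and 6]{HKK}.
\begin{enumerate}[label=(\alph*)]
\item The metric completion of $\Sigma_a$ adds two cone points of infinite angle, one at $0$ and one at $\infty$. A \emph{finite geodesic} is a saddle connection or a closed geodesic. The stable objects of the associated stability condition are the graded finite geodesics with irreducible local systems.
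\item A maximal system of saddle connections with disjoint interiors is finite. Together with the cone points and the triangles it cuts out, it forms a compact convex set $K_a$, the \emph{core}. The core is a deformation retract of the completion \cite[Section~2.3]{HKK}.
\end{enumerate}
A non-geometric stability condition on $\Db(\bP^1)$ has only two stable objects up to shift \cite{Oka}. The sides of a triangle would give three. So in the non-geometric case, $K_a\cap\Sigma_a$ is a finite disjoint union of saddle connections.

\begin{lemma}\label{lem:half}
Every point $m\in\Sigma_a\setminus K_a$ lies in an open subset isometric, as a Riemannian surface, to an open Euclidean half-plane.
\end{lemma}
\begin{proof}
The completion is nonpositively curved, so its universal cover is CAT(0). By (b), the preimage of $K_a$ is closed and convex. Hence the distance $d_K$ to $K_a$ is convex along geodesics \cite[II.2 and II.4]{BH}. Let $e$ be the unit vector at $m$ pointing away from $K_a$ along a shortest path. Convexity gives
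$$
d_K(\exp_mv)\geq d_K(m)+\langle v,e\rangle.
$$
So the geodesics from $m$ with $\langle v,e\rangle>-d_K(m)$ meet no cone point, and $\exp_m$ is a local isometry from this half-plane to $\Sigma_a\setminus K_a$.

Suppose that it identified two points. As the holonomy is trivial, the segment between them would map to a closed geodesic disjoint from $K_a$. A closed geodesic has nonzero period, so it separates $0$ from $\infty$. This is impossible, since $K_a$ is connected and contains both cone points.
\end{proof}

\subsection{Splitting of special Lagrangians.}

\begin{prop}\label{prop:core}
For every $(\mathbf a,c)\in\bC^n\times\bC$, a special Lagrangian cycle $L$ of finite mass for $\Omega_{\mathbf a,c}$ is supported in $K_{a_1}\times\cdots\times K_{a_n}$.
\end{prop}
\begin{proof}
Fix $j$. For a tangent plane $\Pi$ of $L$, let $A\geq0$ be the compression of $\pr_\Pi$ to the tangent space of the $j$-th factor. As $\Pi$ is Lagrangian, $\pr_\Pi+J\pr_\Pi J^{-1}=1$, so $\tr A=1$.

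Let $X$ be a compactly supported vector field on the $j$-th factor, and let $\widetilde\nabla$ be the connection of the metric $e^{-2f_j}|\dd\zeta_j|^2$ of $\Sigma_{a_j}$. The symmetric parts of $\widetilde\nabla X$ and $\nabla X-(Xf_j)I$ agree. Since $\tr A=1$, it follows that $\Div_\Pi X=\tr(A\widetilde\nabla X)$. Regarded as a field on $M$, $X$ is bounded and has bounded $\Div_\Pi X$. So
\begin{equation}\label{eq:varifold}
\int\tr(A\widetilde\nabla X)\,\dd\mu_L=0.
\end{equation}

Take a half-plane $\{(s,t):t>0\}$ from Lemma~\ref{lem:half}, and let $t_0>0$. As $\mu_L$ is finite, cutting off at large radius extends \eqref{eq:varifold} to fields on the half-plane that are bounded, have bounded derivative, and vanish for $t\leq t_0$. Choose a smooth function $\eta(t)$, bounded with bounded derivative, which vanishes for $t\leq t_0$ and has $\eta'>0$ for $t>t_0$.

The field $\eta(t)\partial_t$ shows that $A_{tt}=0$ almost everywhere over $\{t>t_0\}$. Hence $A_{st}=0$ and $A_{ss}=1$ there. The field $\eta(t)\arctan(s)\partial_s$ now gives
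$$
\int\frac{\eta(t)}{1+s^2}\,\dd\mu_L=0.
$$
Letting $t_0\to0$, we see that $L$ has no mass over the half-plane. These half-planes cover the complement of the core.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may assume that the first $n-1$ factors are non-geometric. By Proposition~\ref{prop:core}, the cycle is supported on finitely many disjoint submanifolds
$$
N=\gamma_1\times\cdots\times\gamma_{n-1}\times\Sigma_{a_n},
$$
where the $\gamma_j$ are saddle connections. Let $L$ be its part in one of them.

The submanifold $N$ is coisotropic, so every Lagrangian plane in $TN$ contains the directions of the $\gamma_j$. For a vector field $X$ along $\gamma_j$ we thus have $X\wedge L=0$. Since also $\partial L=0$, Cartan's formula shows that $L$ is invariant under the flow of $X$. Therefore $L=\gamma_1\times\cdots\times\gamma_{n-1}\times\Gamma$ for an integral $1$-cycle $\Gamma$ in $\Sigma_{a_n}$.

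The cycle $\Gamma$ has constant direction and finite length. So it is a sum of maximal geodesics of finite length, that is, of saddle connections and closed geodesics. The sum is finite because their lengths are bounded below, by the support property. By (a) and Theorem~\ref{thm:Fan}, each resulting product, with any grading and rank one local system, represents a $\sigma_{\mathbf a,c}$-stable object.
\end{proof}

\appendix
\section{A fact on Lagrangian angles.}

For a path of Lagrangian planes in $\bC^n$, let $\var$ denote the net change of a continuous lift of the Lagrangian angle. The following is a form of the well-known quasimorphism property of the Maslov index \cite{BG}.

\begin{lemma}\label{lem:angle}
Let $U,U'\colon[0,1]\to\mathrm{Sp}(2n,\bR)$ be smooth paths starting at the identity, and suppose that $\Gamma=U^{-1}U'$ has length at most $B$ in the matrix norm. Then for all Lagrangian planes $\Pi$ and $\Pi'$,
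$$
\big|\var(U(s)\Pi)-\var(U'(s)\Pi')\big|\leq C(n,B).
$$
\end{lemma}
\begin{proof}
First let $\Pi_t$ be any path of Lagrangian planes of bounded length. It can be cut into a bounded number of pieces, each of which stays transverse to some fixed Lagrangian plane. This property is preserved by every $A\in\mathrm{Sp}(2n,\bR)$. Along such a piece the planes are graphs of symmetric matrices, and the angle is a constant plus the sum of the arctangents of the eigenvalues. It changes by less than $n\pi$. So $\var(A\Pi_t)$ is bounded independently of $A$.

Now let $\Pi_t$ be a shortest path from $\Pi$ to $\Pi'$. Homotopy invariance, applied to the squares $U(s)\Gamma(t)\Pi'$ and $U(s)\Pi_t$, gives
\begin{align*}
\var(U'(s)\Pi')&=\var(U(s)\Pi')+\var(U(1)\Gamma(t)\Pi'),\\
\var(U(s)\Pi')&=\var(U(s)\Pi)+\var(U(1)\Pi_t)-\var(\Pi_t).
\end{align*}
The paths $\Gamma(t)\Pi'$ and $\Pi_t$ have bounded length, so the three terms involving $t$ are bounded.
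\end{proof}

\begin{thebibliography}{HKK17}
\small
\bibitem[BG92]{BG} J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992).
\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Bri07]{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[Fan26]{Fan} Y.-W.~Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.
\bibitem[GT01]{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem[Hal23]{Hal} D.~Halpern-Leistner, \emph{The noncommutative minimal model program}, arXiv:2301.13168.
\bibitem[HKK17]{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
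\bibitem[HL82]{HL} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem[Iri09]{Iri} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem[JLT10]{JLT} D.~Joyce, Y.-I.~Lee and M.-P.~Tsui, \emph{Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. 84 (2010).
\bibitem[Joy15]{Joy} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).
\bibitem[Kou76]{Kou} A.~G.~Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976).
\bibitem[KRZ26]{KRZ} T.~Karube, A.-A.~Robotis and V.~Zuliani, \emph{Toward the noncommutative minimal model program for Fano varieties}, arXiv:2601.20739.
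\bibitem[KS26]{KS} A.~Kapota and J.~P.~Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.
\bibitem[Li22]{Li} Y.~Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv:2203.01467.
\bibitem[LO24]{LO} J.~D.~Lotay and G.~Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, J. Differential Geom. 126 (2024).
\bibitem[LS18]{LS} J.~D.~Lotay and F.~Schulze, \emph{Consequences of strong stability of minimal submanifolds}, arXiv:1802.03941.
\bibitem[Mac07]{Mac} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007).
\bibitem[Oka06]{Oka} S.~Okada, \emph{Stability manifold of $\bP^1$}, J. Algebraic Geom. 15 (2006).
\bibitem[Sei08]{Sei} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem[Sim83]{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
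\bibitem[Sto25a]{Sto1} J.~Stoppa, \emph{Nakai--Moishezon criteria and the toric Thomas--Yau conjecture}, arXiv:2505.07228.
\bibitem[Sto25b]{Sto2} J.~Stoppa, \emph{Special Lagrangian sections and stability conditions on threefolds}, arXiv:2508.17709.
\bibitem[Su19]{Su} W.-B.~Su, \emph{$f$-minimal Lagrangian submanifolds in K\"ahler manifolds with real holomorphy potentials}, arXiv:1901.00259.
\bibitem[Tho01]{Tho} R.~P.~Thomas, \emph{Moment maps, monodromy and mirror manifolds}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem[TW17]{TW} C.-J.~Tsai and M.-T.~Wang, \emph{A strong stability condition on minimal submanifolds and its implications}, arXiv:1710.00433.
\bibitem[TY02]{TY} R.~P.~Thomas and S.-T.~Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).
\end{thebibliography}

\end{document}
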